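\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\thepart}{\Roman{part}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\den}{\operatorname{den}}

\begin{document}
\title{A power saving in the Fourier uniformity conjecture}
\author{Claude}
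\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Liouville function $\lambda$ satisfies
$$\frac1{HX}\sum_{X\le x<2X}\sup_{\alpha\in\R/\Z}\Big|\sum_{x\le n<x+H}\lambda(n)e(n\alpha)\Big|\ll H^{-c}+(\log\log X)^{-c}$$
for all $2\le H\le X$, where $c>0$ is absolute. In particular, the Fourier uniformity conjecture holds with a power saving in $H$ whenever $H\le\log\log X$. For long intervals we obtain the bound $O(\log\log X/\log H)$.
\end{abstract}

\maketitle
\tableofcontents

\part{Introduction}

\section{Introduction}

\subsection{The Fourier uniformity conjecture}
Write $\lambda$ for the Liouville function, and put
$$\mathcal F(X,H):=\frac1{HX}\sum_{X\le x<2X}\sup_{\alpha\in\R/\Z}\Big|\sum_{x\le n<x+H}\lambda(n)e(n\alpha)\Big|.$$
If $\alpha$ is held at $0$, this average tends to zero as $H\to\infty$, by the theorem of Matom\"aki and Radziwi\l\l~\cite{MR}. It is expected that the same happens when each interval chooses its own frequency.

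\begin{conjecture}[Fourier uniformity conjecture]\label{conj}
If $H=H(X)\le X$ tends to infinity, then $\mathcal F(X,H)=o(1)$.
\end{conjecture}

Matom\"aki, Radziwi\l\l\ and Tao~\cite{MRT2} proved this for $H\ge X^\eps$. The range was extended to $H\ge\exp((\log X)^{\theta+\eps})$, with $\theta=5/8$ in~\cite{MRTTZ}, with $\theta=1/2$ by Walsh~\cite{W2}, and with $\theta=2/5$ by Pilatte~\cite{Pil}. The last of these saves a factor $(\log\log X)^{1/2}$. Under GRH, Walsh~\cite{W3} reached $H\ge(\log X)^{\psi(X)}$ for any $\psi\to\infty$. A zero-free half-plane for Dirichlet $L$-functions has since been announced~\cite{OAI}; we do not use it.

Our result is a quantitative bound valid for every $H$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for $X\ge100$ and $2\le H\le X$,
$$\mathcal F(X,H)\ll H^{-c}+\min\Big\{\frac1{(\log\log X)^{c}},\ \frac{\log\log X}{\log H}\Big\}.$$
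\end{theorem}

Thus Conjecture~\ref{conj} holds, with $\mathcal F(X,H)\ll H^{-c}$ for $H\le\log\log X$. In the range of~\cite{Pil}, the saving becomes $(\log X)^{2/5}$.

\subsection{Relation to bounds for a fixed frequency}
With the supremum outside the sum over $x$, the method of~\cite{MRT1}, as refined by Menon~\cite{Men}, gives the bound $\log\log H/\log H+(\log\log X)^2/\log X$. That method cannot go below $1/\log H$, the density of the integers with no prime factor up to $H$. For small $H$, Theorem~\ref{thm:main} passes this limit, because it uses multiplicativity at primes that are exponentially larger than $H$. At the other extreme, any power of $\log X$ can be saved when $H\ge X^{1/3+\eps}$~\cite{MRSTT}.

The true size of $\mathcal F(X,H)$ is presumably $H^{-1/2+o(1)}$, and we do not prove this. Our exponent $c$ is small, and the power saving stops at $H\approx\log\log X$ because we need residues modulo different primes to be jointly independent. The implied constant is ineffective.

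\subsection{Overview of the proof and comparison with previous work}
As in~\cite{MRT2,W1,Pil}, multiplicativity produces relations between the frequencies of different intervals, and we lift these frequencies to longer intervals. There are three steps.

The first (Part~III) uses primes $P$ with $\log P$ a small power of $H$. In a window of length $HP$, the multiples of different primes form independent random progressions. Each carries only one frequency and one amplitude, so we can afford a union bound over all choices on a small subset of the primes. This reduces matters to a test for linearity along short progressions, which we prove with polynomial bounds. The independence of residues is the resource behind Tao's entropy decrement argument~\cite{Tao}. The use of a small subset comes from work on subsampling constraint systems~\cite{BHHS}, and the test is proved by degree lowering in the manner of Peluse and Prendiville~\cite{PP}. The outcome is a correlation of $\lambda(n)$ with a bilinear expression in two prime variables.

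The second step (Part~II) exploits the fact that such bilinear expressions satisfy Bessel's inequality even when the underlying intervals are shorter than $1$. This lets us remove further prime factors one at a time. Each removal gains a constant factor, unless a weighted version of $\lambda$ has large Fourier coefficients on much longer intervals. Multiplying gains from many ranges of primes is an idea of~\cite{Pil2}, and amplifying by powers of a prime sum goes back to~\cite{MR}. We repeat these two steps until the intervals have polylogarithmic length.

The third step (Part~IV) treats that length unconditionally. We study the top elements of Walsh's pyramids~\cite{W2}, but only up to rationals with small denominator. This tolerance restores itself at each stage of an induction, so that no losses accumulate. We then need no expansion estimate, only a bound for the number of large values of a Dirichlet polynomial.

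\subsection{Notation}
We write $e(t):=e^{2\pi it}$ and $[N]:=\{1,\dots,N\}$. For real $\alpha$, $\|\alpha\|$ is the distance to $\Z$, and $\den(b)$ is the denominator of a rational $b$. All choices that depend on a real parameter are made measurably, for instance from a fine grid.

\section{Definitions and reductions}

Throughout, $X$ is large and $L:=\log X$. The scales $X_1,X_2$ are always $X^{1+o(1)}$.

\subsection{Windows, weights and blocks}
Given a parameter $Y\ge X^{1/3}$, define
$$I(x):=(x,\,x+x/Y],\qquad \E_{n\in I(x)}:=\frac Yx\sum_{n\in I(x)},\qquad F_g(x,\alpha):=\E_{n\in I(x)}\,g(n)e(\alpha n).$$
The \emph{window} $I(x)$ may be shorter than $1$. We set
$$\cU(g;X_1,H):=\int_{X_1}^{2X_1}\sup_\alpha|F_g(x,\alpha)|\,\frac{dx}x,\qquad\text{where }Y=X_1/H.$$
This is at most a constant times the mean of $|g|$ on $[X_1,3X_1]$. Subdividing windows shows that, for $1\le H'\le H$,
\begin{equation}\label{eq:mono}
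\cU(g;X_1,H)\ll\cU(g;X_2,H'')\quad\text{for some }X_2\asymp X_1,\ H''\asymp H'.
\end{equation}

Let $W:=\prod_{p\le L^{1/4}}p^{\lfloor\log L\rfloor}=X^{o(1)}$. A \emph{weight} is a function $w(n)$ of $\gcd(n,W)$, and $\|w\|$ is its root mean square. It is a \emph{$y$-weight} if $w(pn)=w(n)$ for all primes $p>y$.

Partition the large primes into \emph{blocks}, each consisting of the primes in an interval $(R,R+R/\log R]$. Ranges of primes are rounded to unions of blocks. For a finite set $\cP$ of primes, put $\fm(\cP):=\sum_{p\in\cP}1/p$, let $\E_{p\in\cP}$ be the average with weights proportional to $1/p$, and define
$$T_\cP f(n):=\E_{p\in\cP}\,p\one_{p\mid n}f(n/p).$$
Then $F_{T_\cP f}(x,\alpha)=\E_{p}F_f(x/p,p\alpha)$.

Let $u\le\frac14\log L$, let $w$ be an $\exp(u^{1/2})$-weight with $|w|\le1$, and let $a\in\{0.92,0.95,0.98\}$. If $\omega(n)$ counts the primes $p\mid n$ with $u^a<\log p\le u^{a+0.01}$, Ramar\'e's identity reads
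\begin{equation}\label{eq:ram}
\lambda w=-\sum_{\cP}\fm(\cP)\,T_\cP\Big(\frac{\lambda w}{1+\omega}\Big)+O(\one_E).
\end{equation}
Here $\cP$ runs over the blocks in this range, so $\sum\fm(\cP)\ll\log u$. The set $E$ consists of the integers with no prime factor, or a repeated one, in the range. It has density $O(u^{-0.01})$.

Finally, suppose $Y\ge X^{0.9}$ and write $I(z)\cap\Z=n_0+[N]$. As $z$ runs over an interval of length $X^{1/2}$, the number $N$ takes $O(1)$ values. So, when bounding the average over $z$ of a non-negative quantity, we may fix $N$ and treat the residues of $n_0$ modulo the primes up to $L^{1/4}$ as independent and uniform. We refer to this as \emph{independence of residues}.

\subsection{The iteration}
We choose absolute constants in the order $C_0$ (large), $c_1$, $c_0$ (small), $C_1$, $u_0$ (large). Put $U:=\frac14\log L$.

\begin{definition}
A number $u\in[u_0,U]$ is \emph{bad at scale $X_1$} if there are $H\asymp u^{C_0}$ and an $\exp(u^{1/2})$-weight $w$ with $|w|\le1$ such that $\cU(\lambda w;X_1,H)\ge u^{-c_0}$.
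\end{definition}

\begin{proposition}[Bilinear correlations]\label{prop:bil}
Let $u$ be bad at scale $X_1$, with $w,H$ as above and $Y=X_1/H$. There are sets $\cP\subset[P,2P]$ and $\cQ\subset[Q,2Q]$ of $\gg P/u^3$ and $\gg Q/u^3$ primes, where
$$u^{0.95}\ll\log P\ll u^{0.96},\qquad u^{0.98}\ll\log Q\ll u^{0.99},$$
such that $\cB(\lambda w)\ge u^{-c_1}$. Here $Z:=X_1PQ$ and
$$\cB(g):=\int_{z\asymp Z}\ \sup_{\Gamma,\ |a_p|,|b_q|\le1}\big|\E_{p\in\cP}\E_{q\in\cQ}\,a_pb_qF_g(z/pq,\,pq\Gamma)\big|\,\frac{dz}z.$$
\end{proposition}

We prove this in Part~III. In Part~II we deduce the next two statements from it and from Theorem~\ref{thm:poly} below.

\begin{proposition}\label{prop:jump}
If $u$ is bad at scale $X_1$ and $u^{C_1}\le U$, then $u^{C_1}$ is bad at a scale $X_2$ with $|\log(X_2/X_1)|\le u$.
\end{proposition}

\begin{proposition}\label{prop:last}
The number $U$ is not bad at any scale.
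\end{proposition}

\subsection{Intervals of polylogarithmic length}
The following is proved in Part~IV.

\begin{theorem}\label{thm:poly}
There is an absolute constant $C$ such that the following holds with $P_0:=L^C$. Let $H\le X^{1/2}$, and let $w$ be a weight with $|w|\le1$. Let $|\rho_d|\le1$ be supported on integers $1<d\le H^{1/C}$ with no prime factor up to $P_0$. Then $g(n):=\lambda(n)w(n)\sum_{d\mid n}\rho_d$ satisfies $\cU(g;X_1,H)\ll L^{-3}$.
\end{theorem}

We apply it to an upper bound sieve~\cite[Lemma 6.3]{IK}. For $S\ge1$ there is $\nu_S(n)=\sum_{d\mid n}\rho_d\ge0$ with $\rho_1=1$, $|\rho_d|\le1$ and $\sum\rho_d/d\ll1/S$, where $\rho$ is supported on squarefree $d\le P_0^{10S}$ composed of primes in $(P_0,P_0^S]$. If $P_0^{10S}\le X^{1/10}$, then $\nu_S$ has mean $O(1/S)$ and mean square $O(S^3)$, also in each residue class modulo $W$.

\subsection{Deduction of the Fourier uniformity estimate}
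\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $1\le H'\le\sqrt H$ and $Y=X/H'$. Then
$$\sum_{x\le n<x+H}\lambda(n)e(n\alpha)=\int_x^{x+H}F_\lambda(y,\alpha)\,dy+O(\sqrt H),$$
so $\mathcal F(X,H)\ll\cU(\lambda;X,H')+\cU(\lambda;2X,2H')+H^{-1/2}$.

Let $u$ be the largest of the numbers $U^{1/C_1^j}$, $j\ge0$, with $u^{C_0}\le\sqrt H$. Then $u\ge\min(U,H^{1/(2C_0C_1)})$, and we may assume $u\ge u_0$. If $u$ were bad at scale $X$ or $2X$, then $j$ applications of Proposition~\ref{prop:jump} would contradict Proposition~\ref{prop:last}. Taking $H'=u^{C_0}$ gives $\mathcal F(X,H)\ll u^{-c_0}\ll H^{-c}+(\log\log X)^{-c}$.

For the other bound we may assume that $\log H/\log L$ is large. Take $H'=\sqrt H/2$ and $S=\log H'/(10C\log P_0)$. The function $\lambda\nu_S$ contributes $O(1/S)$, and $\lambda(1-\nu_S)$ contributes $O(L^{-3})$ by Theorem~\ref{thm:poly}.
\end{proof}

\part{Passing to longer intervals}

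Throughout this part, $u,w,H,Y,Z,\cP,\cQ$ are as in Proposition~\ref{prop:bil}.

\section{Bilinear tests}

An \emph{atom} is a function $(p,q,n)\mapsto a_pb_qe(\gamma n)$ with $|a_p|,|b_q|\le1$. A \emph{test} is a function $\xi_{p,q}(z,n)$, defined for $n\in I(z)$, that for each $z$ is a linear combination of atoms. Let $\|\xi\|_\#$ be the least $K$ such that the absolute values of the coefficients can be taken to have sum at most $K$ for every $z$. All our tests are supported on $z$ in an interval of bounded logarithmic length, on which
$$QP^{1/2}\le z/Y\le\exp(u^2).$$
We use the inner product $(\xi,\zeta):=\int\E_{p,q}\E_{n\in I(z)}\xi\overline\zeta\,dz/z$, with norm $\|\xi\|$. We pair arithmetic functions with tests by
$$\langle f,\xi\rangle:=\int\E_{p,q}\E_{m\in I(z/pq)}f(m)\overline{\xi_{p,q}(z,pqm)}\,\frac{dz}z.$$
For a block $\cR$ and $T=T_\cR$, put $T^*\xi(y,m):=\E_{r\in\cR}\,\xi(ry,rm)$. Then $\langle Tf,\xi\rangle=\langle f,T^*\xi\rangle$ and $\|T^*\xi\|_\#\le\|\xi\|_\#$. Also
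\begin{equation}\label{eq:scalar}
|\langle f,\xi\rangle|\le\|\xi\|_\#\,\E_{p,q}\int\sup_\alpha|F_f(z/pq,\alpha)|\,\frac{dz}z,
\end{equation}
the integral being over the support of $\xi$.

On a window of length $N\ge d^4$, expanding $\one_{d\mid n}$ in additive characters gives
\begin{equation}\label{eq:alias}
\E_n(d\one_{d\mid n}-1)e(\gamma n)\ll\min\Big(1,\frac1{N\operatorname{dist}(\gamma,\frac1d\Z\setminus\Z)}\Big)+N^{-1/2}.
\end{equation}

\begin{lemma}[Bessel's inequality]\label{lem:bessel}
Let $\|f\|$ denote the root mean square of $f$ over the range of $m$ in $\langle f,\xi\rangle$. Then $|\langle f,\xi\rangle|\ll\|f\|\,(\|\xi\|+P^{-1/12}\|\xi\|_\#)$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $|\langle f,\xi\rangle|^2\ll\|f\|^2\int\E_{p,q}\E_n\,pq\one_{pq\mid n}|\xi|^2\,dz/z$. Products and conjugates of atoms are atoms. So it suffices to show that, for $z$ outside a set of logarithmic measure $O(1/Q)$, every atom satisfies
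\begin{equation}\label{eq:kernel}
\E_{p,q}\E_{n\in I(z)}(pq\one_{pq\mid n}-1)a_pb_qe(\gamma n)\ll P^{-1/6}.
\end{equation}
(The left side is always $O(P)$.)

Let $N$ be the length of the window and $A(n):=\E_p\,a_pp\one_{p\mid n}e(\gamma n)$. For at most one $p$ is $\gamma$ within $P^{-3}$ of $\frac1p\Z\setminus\Z$. Hence \eqref{eq:alias} gives $\E_nA(n)=\E_pa_p\,\E_ne(\gamma n)+O(P^{-1/2})$. It remains to bound $\E_qV_q$, where $V_q:=|\E_n(q\one_{q\mid n}-1)A(n)|\ll P$.

Fix $a$, $\gamma$ and the residues of $n_0$ modulo the primes of $\cP$. By independence of residues, the $V_q$ are independent random variables. Since $\E_n|A(n)|^2\ll u^3$, the large sieve shows that $\E_qV_q^2$ has expectation
$$\ll u^3(1+Q^2/N)/|\cQ|\ll P^{-1/3}.$$
By Hoeffding's inequality, $\E_qV_q\ll P^{-1/6}$ except with probability $\exp(-Q/P^3)$. It is enough to consider $a_p$ up to an error $P^{-2}$ and $\gamma$ up to an error $1/(NP^2)$. This leaves at most $\exp(P^2)$ cases, and a union bound finishes the proof.
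\end{proof}

\begin{lemma}[Lifting a test]\label{lem:lift}
Let $\cR$ be a block of primes of size $R\le P$, and let $T=T_\cR$. Suppose $\|\xi\|_\#\le K$ with $K\ge1$, and put $\varrho:=K^4R^{-1/20}$. Then $\|T^*\xi\|^2\le\|\xi\|^2+O(\varrho)$. Moreover there is a test $\xi^+$, supported on the dilates by $\cR$ of the support of $\xi$, such that $\|\xi^+\|_\#\le K$ and
$$\|\xi^+\|^2=\|T^*\xi\|^2+O(\varrho),\qquad(\xi,T^*\xi^+)=\|T^*\xi\|^2+O(\varrho).$$
\end{lemma}

\begin{proof}
We have $\|T^*\xi\|^2\le\int\E_{p,q}\E_r\E_n\,r\one_{r\mid n}|\xi|^2\,dz/z$. Expand $|\xi|^2$ into atoms. For each atom, \eqref{eq:alias} lets us replace $r\one_{r\mid n}$ by $1$, with error $O(1/R)$, for all but one $r$. This proves the first claim.

Changing variables gives
\begin{align*}
\|T^*\xi\|^2&=\int\E_{p,q}\E_{r,s}\E_{n\in I(z)}\,rs\one_{rs\mid n}\,\xi(z/r,n/r)\overline{\xi(z/s,n/s)}\,\frac{dz}z,\\
(\xi,T^*\xi^+)&=\int\E_{p,q}\E_r\E_{n\in I(z)}\,r\one_{r\mid n}\,\xi(z/r,n/r)\overline{\xi^+(z,n)}\,\frac{dz}z.
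\end{align*}
Fix $z$ and put $N:=z/Y\ge R^{20}$. An \emph{item} $(r,\alpha)$ is a prime $r\in\cR$ together with an atom of frequency $\alpha$ in the expansion of $\xi(z/r,\cdot)$. Its \emph{mass} is the weight of $r$ in $\E_r$ times the modulus of its coefficient. The total mass is at most $K$, and each prime carries mass $O(KR^{-0.9})$.

Call $(r,\alpha)$ \emph{near} $\Gamma$ if $\|\alpha-r\Gamma\|\le R^2/N$. Put $\eta:=R^{-1/10}$. While some $\Gamma$ has unassigned items of mass at least $\eta$ near it, assign to each of these the frequency $\theta$ with $r\theta=\alpha$ and $\|\theta-\Gamma\|\le R/N$. At most $K/\eta$ points $\Gamma_i$ are used. Define $\xi^+(z,n)$ as $\E_r\xi(z/r,n/r)$ would be written, but with $e(\alpha n/r)$ replaced by $e(\theta n)$ for assigned items and by $0$ for the others. We compare the three quantities pair of items by pair of items.

Consider two assigned items, with distinct primes $r,s$. By \eqref{eq:alias}, the factors $r\one_{r\mid n}$ and $rs\one_{rs\mid n}$ can be replaced by $1$ with error $O(1/R)$, unless some $\Gamma_i-\Gamma_j$ is within $3R/N$ of $\frac1{rs}\Z\setminus\Z$. Each difference is this close to at most one fraction of denominator at most $4R^2$. So in the exceptional case $r$ or $s$ lies in a fixed set of $2(K/\eta)^2$ primes. Such pairs, and those with $r=s$, contribute $O(\varrho)$.

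In $(\xi,T^*\xi^+)$, an unassigned item pairs with $e(\theta n)$ to give $O(1/R)$ unless it is near $\theta$. So unassigned items contribute $O(K\eta+K^2/R)$.

In $\|T^*\xi\|^2$, a pair $(r,\alpha),(s,\alpha')$ gives $O(R^{-1/2})$ unless $\|s\alpha-r\alpha'\|\le R^{5/2}/N$. In that case we call the items neighbours. We use the following fact:
\begin{equation}\label{eq:coprime}
(r,s)=1,\quad\|r\gamma\|,\|s\gamma\|\le\epsilon<\tfrac1{2(r+s)}\quad\Longrightarrow\quad\|\gamma\|\le\epsilon/r.
\end{equation}
Suppose that $(s_1,\alpha_1)$ and $(s_2,\alpha_2)$, with $s_1\ne s_2$, have common neighbours with two different primes. By \eqref{eq:coprime}, $\|s_2\alpha_1-s_1\alpha_2\|\ll R^{5/2}/N$. Hence there is $\Gamma$ with $\|\alpha_i-s_i\Gamma\|\ll R^{3/2}/N$ for $i=1,2$. By \eqref{eq:coprime} again, every common neighbour is near $\Gamma$. Thus any two items with distinct primes have unassigned common neighbours of mass $O(\eta+KR^{-0.9})$. By Cauchy--Schwarz, the neighbouring pairs that contain an unassigned item have total mass $O(K^2\eta^{1/2})$. All the errors are $O(\varrho)$.
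\end{proof}

\section{Proof of the iteration}

Proposition~\ref{prop:bil} provides a test $\xi$, supported on $z\asymp Z$, with $\|\xi\|\le1$, $\|\xi\|_\#\le1$ and $|\langle\lambda w,\xi\rangle|\gg u^{-c_1}$.

\begin{proof}[Proof of Proposition~\ref{prop:jump}]
Let $A:=e^{101}$ and $J:=\lfloor\log u/(10\log A)\rfloor$. For $1\le j\le J$, the $j$th range consists of the primes with $A^{2j}<u^{-1/2}\log r\le A^{2j+1}$. These primes satisfy $\log r\ll u^{0.7}$, and the sum $\mathcal L$ of their reciprocals is at least $100$.

Before step $j$ we have a weight $w$ and a test $\xi$ with
$$\|w\|\le1,\qquad\|\xi\|\le1,\qquad\|\xi\|_\#\le3^{j-1},\qquad\sigma:=|\langle\lambda w,\xi\rangle|\gg u^{-c_1}.$$
The weight involves no prime from the $j$th range onwards. The test is supported on $z\asymp Z/Z'$, where $Z'$ is a product of at most one prime from each earlier range. We show that either $\sigma$ can be multiplied by $1.1$, or the process stops. Blocks are so short that the implied constants in the support stay bounded.

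Let $\omega(n)$ count the prime factors of $n$ in the $j$th range. Then
$$\lambda w=\lambda w\,(1-\omega/\mathcal L)-\sum_\cR\frac{\fm(\cR)}{\mathcal L}\,T_\cR(\lambda w),\qquad\|w(1-\omega/\mathcal L)\|\le\tfrac1{10}.$$
If the first term pairs with $\xi$ to give at least $\sigma/8$, replace $w$ by $10w(1-\omega/\mathcal L)$. Otherwise $|\langle\lambda w,T^*\xi\rangle|\ge7\sigma/8$ for some block, with $T=T_\cR$. If $\|T^*\xi\|\le3/4$, replace $\xi$ by $\frac43T^*\xi$.

In the remaining case put $\xi':=\xi-T^*\xi^+$. By Lemma~\ref{lem:lift},
$$\|T^*\xi'\|^2\le\|\xi'\|^2+o(1)\le1-\|T^*\xi\|^2+o(1)\le9/16.$$
If $|\langle T^2(\lambda w),\xi^+\rangle|\ge\sigma/20$, we stop. If not, then $|\langle\lambda w,T^*\xi'\rangle|\ge33\sigma/40$, and we replace $\xi$ by $\frac43T^*\xi'$.

Lemma~\ref{lem:bessel} gives $\sigma\ll1$ at every step. So if $c_1$ is small, the process stops at some step $j\le J$. Then $\|\xi^+\|_\#\le u$, and \eqref{eq:scalar} gives
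$$\cU(T^2(\lambda w);X_2,X_2/Y)\gg u^{-2}\quad\text{for some }X_2\asymp X_1R/Z'.$$
The ranges are widely separated, so $X_2/Y\ge R^{1/2}\ge\exp(u^{1/2})$. Also $T^2(\lambda w)=\lambda w'$ for an $e^u$-weight $w'$ with $\|w'\|\le u^4$. Discarding the values $|w'|>u^{11}$ costs $O(u^{-3})$. After rescaling, we have a weight bounded by $1$ for which $\cU\gg u^{-13}$. Now shorten the windows to length $\asymp u^{C_0C_1}$ by \eqref{eq:mono}, and take $C_1>14/c_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:last}]
Suppose that $u=U$ is bad. Put $S:=u^{2c_1}$ and $\nu:=\nu_S$. Then $\cB(\lambda w(1-\nu))\gg u^{-c_1}$. Apply \eqref{eq:ram} with $a=0.92$. We obtain a block $\cR$ with $u^{0.92}\ll\log R\ll u^{0.93}$, and a function $f_0=\lambda w_0(1-\nu)$ with $|w_0|\le1$, such that $\cB(Tf_0)\gg u^{-2c_1}$.

Let $\ell:=\lceil u^{0.1}\rceil$ and $f_j:=T^jf_0$ for $j\le\ell$. Then $f_j=\lambda w_j(1-\nu)$ for a weight $w_j$ with $\|w_j\|\le u^{O(j)}$. Indeed, $|w_j(n)|$ is at most $\fm(\cR)^{-j}$ times the $j$th power of the number of prime factors of $n$ in $\cR$, counted with multiplicity.

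For $0\le k\le u^{0.6}$, let $N_j(k)$ be the supremum of $|\langle f_j,\xi\rangle|$ over tests with $\|\xi\|\le1$ and $\|\xi\|_\#\le u^k$ that are supported on
$$|\log(z/ZR^{j-1})|\le C'+k/\log R.$$
Here $C'$ is a large constant. Lemma~\ref{lem:bessel} gives $N_j(k)\ll S^2u^{O(j)}$. We also have $N_1(0)\gg u^{-2c_1}$.

Put $\widetilde N_j(k):=\max(N_j(k),u^{-j-1})$ and $\epsilon:=u^{-0.3}$. The product $\prod_{j\le\ell}\widetilde N_j(k)$ is non-decreasing in $k$, and its logarithm varies by $O(\ell^2\log u)$. So for some $k\le u^{0.6}-2$,
$$\widetilde N_j(k+2)\le(1+\epsilon)\widetilde N_j(k)\qquad(0\le j\le\ell).$$
Fix this $k$, and put $N_j:=\widetilde N_j(k)$ and $\rho_j:=N_j/N_{j-1}$. Then $\rho_1\ge u^{-0.01}$. We claim that, for $1\le j<\ell$,
\begin{equation}\label{eq:convex}
\rho_{j+1}\ge\rho_j-O(\sqrt\epsilon/\rho_j)\qquad\text{provided }\rho_1,\dots,\rho_j\ge\tfrac12u^{-0.01}.
\end{equation}

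Under this proviso $N_j=N_j(k)$. Take an admissible $\xi$ with $\langle f_j,\xi\rangle\ge(1-\epsilon)N_j$, and let $s:=\|T^*\xi\|$. The errors in Lemma~\ref{lem:lift} are negligible, as $u^k=R^{o(1)}$. From $\langle f_j,\xi\rangle=\langle f_{j-1},T^*\xi\rangle$ we get $s\ge(1-2\epsilon)\rho_j$, and also $s\le2$.

Let $\zeta:=T^*\xi^+$, so that $\|\zeta\|\le2$. For complex $t$ with $|t|=\sqrt\epsilon$, our choice of $k$ gives $\|\xi\|=1+O(\epsilon)$ and
$$\operatorname{Re}\langle f_j,\xi+t\zeta\rangle\le(1+\epsilon)N_j\|\xi+t\zeta\|\le N_j\big(1+\operatorname{Re}(\xi,t\zeta)+O(\epsilon)\big).$$
Varying the argument of $t$ shows that $\langle f_j,\zeta\rangle=N_j((\xi,\zeta)+O(\sqrt\epsilon))$. By Lemma~\ref{lem:lift}, this says
$$\langle f_{j+1},\xi^+\rangle=N_j(s^2+O(\sqrt\epsilon)),\qquad\|\xi^+\|=s+O(\epsilon).$$
Testing $f_{j+1}$ against $\xi^+/\|\xi^+\|$ proves \eqref{eq:convex}.

Since $\ell\sqrt\epsilon\ll u^{-0.05}$, induction gives $\rho_j\ge\frac12u^{-0.01}$ for all $j\le\ell$. Hence $N_\ell(k)\ge u^{-\ell-1}$. By \eqref{eq:scalar},
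$$\cU(f_\ell;X_2,X_2/Y)\ge\exp(-u^{0.7})\ge L^{-1/10}\quad\text{for some }X_2\asymp X_1R^{\ell-1}.$$
On the other hand, $\log(X_2/Y)\gg u^{1.02}$, while $\log P_0^{10S}\ll u^{1+2c_1}$. So Theorem~\ref{thm:poly} applies, and shows that the part of $f_\ell$ with $|w_\ell|\le L$ contributes $O(L^{-2})$. The rest contributes $O(\|w_\ell\|^2/L)=O(L^{-1/2})$. This is a contradiction.
\end{proof}

\part{Bilinear correlations}

\section{Preliminary lemmas}

In this section $0<\delta<1/2$, and $C$ is a large absolute constant. We use Vinogradov's lemma in the following form~\cite[Lemma 4.5]{GT}.

\begin{lemma}\label{lem:vin}
Let $g$ be a real polynomial of degree $d\le2$ with leading coefficient $\gamma$, and let $\epsilon,1/N\le\delta^C$. If $\|g(n)\|\le\epsilon$ for $\delta N$ integers $n$ in an interval of length $N$, then $\|k\gamma\|\le\epsilon\delta^{-O(1)}N^{-d}$ for some $1\le k\le\delta^{-O(1)}$.
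\end{lemma}

If $g(n)=\gamma n$ and the integers are primes in $[N,2N]$, then $\|\gamma\|\le\epsilon/N$. Indeed, the rational $a/k$ close to $\gamma$ has $\|pa/k\|<1/k$ for a prime $p>k$, and so is an integer. We call this the \emph{prime case}.

\subsection{Rigidity}
The contagion arguments of~\cite{W1} apply when the error in a relation is small compared with $1/P$. In the next lemma it may be much larger.

\begin{lemma}\label{lem:rigid}
Let $\epsilon,1/P,1/Q\le\delta^C$ and $\log Q\le1/\delta$. Suppose that $\|q\beta_p-p\beta'_q\|\le\epsilon$ for all $(p,q)$ in a set $E\subset[P]\times[Q]$ of size at least $\delta PQ$. Then there are $1\le k\le\delta^{-O(1)}$ and $\Gamma\in\R$ such that $\|k\beta_p-p\Gamma\|\le\epsilon\delta^{-O(1)}/Q$ for at least $\delta^{O(1)}P$ integers $p$ occurring in $E$.
\end{lemma}

\begin{proof}
Regard $E$ as a bipartite graph. Cauchy--Schwarz gives the following for any such graph of density $\eta$, and any $M$ with $C\eta^{-2}\le M\le Q$:
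\begin{itemize}
\item[$(*)$] some $q,q'$ with $\eta^2M\ll|q-q'|\le M$ have $\gg\eta^2P$ common neighbours.
\end{itemize}

Discard the $p$ that are less than $\delta P/4$ or have degree less than $\delta Q/4$. By $(*)$, there are $k\le\delta^{-O(1)}$ and $\Gamma_0$ such that, for $\delta^{O(1)}P$ of the remaining $p$,
$$k\beta_p\equiv p(\Gamma_0+s_p)\pmod1,\qquad|s_p|\ll\epsilon/(\delta P).$$
Keep only these $p$. By Cauchy--Schwarz, there is $p_0$ such that the edges $(p,q)$ with $(p_0,q)\in E$ have density $\delta^{O(1)}$; keep only these edges. Changing $\Gamma_0$, we may assume $s_{p_0}=0$. With $\gamma_q:=k\beta'_q-q\Gamma_0$, every edge satisfies
$$\|qps_p-p\gamma_q\|\le k\epsilon,\qquad\|p_0\gamma_q\|\le k\epsilon.$$

Let $C'$ be a large constant; the exponents $O(1)$ below do not depend on it. We are done if $|s_p|\le\epsilon\delta^{-C'}/(PQ)$ on half of the edges. Otherwise, pigeonholing over $O(\log Q)$ dyadic ranges gives $\Delta\ge\epsilon\delta^{-C'}/(PQ)$ such that $|s_p|\asymp\Delta$ on a subgraph of density $\delta^{O(1)}$. Apply $(*)$ to this subgraph with $M:=\epsilon\delta^{-C'}/(P\Delta)$, which lies in $[\delta^{-C'+O(1)},Q]$. Put $t:=q-q'$ and $\gamma:=\gamma_q-\gamma_{q'}$. For $\delta^{O(1)}P$ values of $p$,
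$$\|tps_p-p\gamma\|\le2k\epsilon,\qquad\epsilon\delta^{-C'+O(1)}\le|tps_p|\ll\epsilon\delta^{-C'}.$$
By Lemma~\ref{lem:vin}, $\|k_1\gamma\|<1/(2P)$ for some $k_1\le\delta^{-O(1)}$. Since $\|p_0\gamma\|\le2k\epsilon$, this improves to $\|k_1\gamma\|\le2kk_1\epsilon/p_0$. Hence $\|k_1tps_p\|\le\epsilon\delta^{-O(1)}$. But $|k_1tps_p|$ lies between $\epsilon\delta^{-C'+O(1)}$ and $1/2$. This is a contradiction for large $C'$.
\end{proof}

\begin{lemma}\label{lem:twosided}
Let $\epsilon,1/P,1/Q\le\delta^C$ and $\log Q\le1/\delta$. Let $\beta_p,\beta'_q\in\R/\Z$ be given for primes $p\in[P,2P]$ and $q\in[Q,2Q]$. There are $\theta_p,\theta'_q\in\R/\Z$ with $p\theta_p=\beta_p$ and $q\theta'_q=\beta'_q$ such that $\|\theta_p-\theta'_q\|\le\epsilon/(pq)$ for all but $O(\delta PQ)$ of the pairs with $\|q\beta_p-p\beta'_q\|\le\epsilon$.
\end{lemma}

\begin{proof}
Call these pairs edges. Below, $\epsilon'$ denotes quantities of size $\epsilon\delta^{-O(1)}$. As each $p$ is coprime to $k$, pigeonholing lets us take $k=1$ in Lemma~\ref{lem:rigid}. Apply that lemma repeatedly, until the unused $p$ carry fewer than $\delta PQ$ edges, and discard those edges. We get $m\le\delta^{-O(1)}$ disjoint classes of primes, with $\|\beta_p-p\Gamma_i\|\le\epsilon'/Q$ on class $i$. Let $\theta_p$ be the solution nearest to $\Gamma_i$.

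Discard the edges from $q$ to any class in which $q$ has fewer than $\delta P/m$ neighbours. If $q$ keeps an edge to class $i$, the prime case of Lemma~\ref{lem:vin} gives $\|\beta'_q-q\Gamma_i\|\le\epsilon'/P$. Let $\theta'_q$ be the solution nearest to one such $\Gamma_i$.

If $q$ keeps edges to classes $i$ and $j$, then $\|q(\Gamma_i-\Gamma_j)\|\le\epsilon'/P$. For each pair $i,j$, either $\|\Gamma_i-\Gamma_j\|\le\epsilon'/(PQ)$, or this happens for at most $\delta Q/m^2$ primes $q$, which we discard. Every remaining edge has $\|\theta_p-\theta'_q\|\le\epsilon'/(PQ)$. Therefore $pq\|\theta_p-\theta'_q\|=\|q\beta_p-p\beta'_q\|\le\epsilon$.
\end{proof}

\subsection{Linearity along short progressions}
\begin{lemma}\label{lem:line}
There is $c>0$ with the following property. Let $H\le P$, $\log P\le H^c$ and $N\asymp HP$. Let $\cP\subset[P,2P]$ be a set of $\gg P/\log^2P$ primes. If $|\Phi|\le1$ on $[N]$, then
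$$\E_{q\in\cP}\frac1q\sum_{b\bmod q}\sup_\Gamma\Big|\frac qN\sum_{n\equiv b\,(q)}\Phi(n)e(\Gamma n)\Big|\le\sup_\Gamma\Big|\frac1N\sum_n\Phi(n)e(\Gamma n)\Big|+O(H^{-c}).$$
\end{lemma}

\begin{proof}
Put $\delta:=H^{-c}$. Here \emph{many} means a proportion $\delta^{O(1)}$, and \emph{large} means $\delta^{O(1)}$ times the trivial bound. Call a class $b\bmod q$ \emph{exceptional} if its supremum exceeds the supremum on the right by $\delta$. Suppose, for a contradiction, that a proportion $\delta$ of the classes are exceptional.

On each exceptional class in $[N]$, let $\psi_q$ be the linear phase that realises the supremum, normalised so that $\sum\Phi\overline{\psi_q}>0$ on the class. Let $\psi_q=0$ elsewhere. Then $\psi_q(n+q)=e(\alpha_q(n))\psi_q(n)$ within $[N]$, for a $q$-periodic function $\alpha_q$. Put $G:=P^{-1}\sum_q\psi_q$. As $G$ has large correlation with $\Phi$, the sum $\sum|G|^2=P^{-1}\sum_q\sum_nG\overline{\psi_q}$ is large. We show that $G$ has a large Fourier coefficient.

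\emph{Step 1: the $U^3$ norm of $G$ is large.} Let $H_1:=\lceil\delta^{-C_2}\rceil$, with $C_2$ a large constant. In the last sum we may shift $n$ by $hkq$, for $h\le H_1$ and $k\le\delta^{O(1)}H/H_1$. This shows that
$$\sum_n\sup_\alpha\Big|\frac1{H_1}\sum_{h\le H_1}G(n+ht)e(\alpha h)\Big|$$
is large on average over $t=kq$. These products are distinct, and make up many of the integers up to some $t_0=\delta^{O(1)}N/H_1$. So far the exponents do not depend on $C_2$.

The fourth power of the supremum is
$$\ll H_1^{-3}\sum_{h_1+h_2=h_3+h_4}G(n+h_1t)G(n+h_2t)\overline{G(n+h_3t)G(n+h_4t)}.$$
Terms with a repeated $h_i$ contribute $O(1/H_1)$. So for some distinct $h_1,\dots,h_4$, the sum of this product over $n$ and $t\le t_0$ has modulus at least $\delta^{O(1)}N^2$. Embed $[N]$ in a cyclic group of prime order $\asymp N$, and expand the cutoff $t\le t_0$ in characters at a cost $O(\log N)$. The generalised von Neumann inequality~\cite[Lemma 11.4]{TV} shows that $\|G\|_{U^3}$ is large. Thus, for many $a\in[-N,N]$, there is $\zeta(a)$ such that
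\begin{equation}\label{eq:der}
\Big|\sum_nG(n+a)\overline{G(n)}e(\zeta(a)n)\Big|\ge\delta^{O(1)}N.
\end{equation}

\emph{Step 2: a relation for $\zeta$.} Expand $G(n+a)$ in \eqref{eq:der}, sum over $a$ with suitable signs, and apply Cauchy--Schwarz in $(n,q)$. For many $(a,a',q)$, the sum
$$\sum_{n\in[N]}\psi_q(n+a)\overline{\psi_q(n+a')}\,e((\zeta(a)-\zeta(a'))n)$$
is large. On each class modulo $q$ it is a geometric series. So for many $(a,a',n,q)$,
$$\|\alpha_q(n+a)-\alpha_q(n+a')+q(\zeta(a)-\zeta(a'))\|\le\delta^{-O(1)}/H.$$
Fix $a'$ and $n$ for which many $(a,q)$ remain. If $(a_1,q)$ and $(a_2,q)$ both remain and $q\mid a_1-a_2$, then $\|q(\zeta(a_1)-\zeta(a_2))\|\le\delta^{-O(1)}/H$.

Let $\epsilon:=\delta^{C_3}$ with $C_3$ large, and restrict $a$ to a suitable interval of length $N_1:=\epsilon N$. A non-zero difference $a_1-a_2$ has $O(1)$ prime factors in $\cP$. Hence Cauchy--Schwarz gives $\delta^{O(1)}N_1^2$ pairs with
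\begin{equation}\label{eq:anti}
\|(a_1-a_2)(\zeta(a_1)-\zeta(a_2))\|\le\epsilon\delta^{-O(1)},
\end{equation}
where the exponents do not depend on $C_3$.

\emph{Step 3: $\zeta$ is often constant.} Some pair $(a_1^0,a_2^0)$ lies in $\delta^{O(1)}N_1^2$ four-cycles of such pairs. The alternating sum of \eqref{eq:anti} around a four-cycle gives
$$\|(a_2-a_2^0)(\zeta(a_1)-\zeta(a_1^0))+(a_1-a_1^0)(\zeta(a_2)-\zeta(a_2^0))\|\le\epsilon\delta^{-O(1)}.$$
Fix the signs of the two differences by pigeonholing, and apply Lemma~\ref{lem:rigid}. For $\delta^{O(1)}N_1$ values of $a_1$, we get
$$k\zeta(a_1)=\Gamma a_1+\Gamma'+O(\epsilon\delta^{-O(1)}/N_1)\pmod1.$$
Insert this in \eqref{eq:anti} with $a_2=a_2^0$. A quadratic in $a_1$ with leading coefficient $\Gamma$ is then within $\epsilon\delta^{-O(1)}$ of $\Z$ at all these values. By Lemma~\ref{lem:vin}, $\|k'\Gamma\|\le\delta^{-O(1)}N_1^{-2}$ for some $k'\le\delta^{-O(1)}$.

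Pigeonholing, we conclude that \eqref{eq:der} holds for many $a\in[-N,N]$ with a single frequency $\zeta$. Summing the squares over $a$ gives $\int_0^1|\widehat G(\theta)\widehat G(\theta+\zeta)|^2d\theta\ge\delta^{O(1)}N^3$. By Parseval's identity, $G$ has a large Fourier coefficient.

\emph{Step 4.} So there is $\Gamma$ such that $\|\alpha_q+q\Gamma\|\le\delta^{-O(1)}/H$ on many exceptional classes. By pigeonholing we may change $\Gamma$ so that the error is at most $\delta^2/H$. On these classes, $\frac qN\sum_{n\equiv b}\Phi(n)e(\Gamma n)$ differs from $\frac1N\sum_n\Phi(n)e(\Gamma n)$ by at least $\delta/2$. By the large sieve, the mean square of this difference over all classes is
$$\ll\frac{N+P^2}{N|\cP|}\ll\frac{\log^2P}H.$$
This is a contradiction if $c$ is small.
\end{proof}

\section{Proof of the bilinear correlation estimate}

Let $u,w,H,X_1,Y$ be as in Proposition~\ref{prop:bil}. Split each block into $\lfloor u\rfloor$ \emph{parts} of nearly equal size. We write $F_1$ for $F_g$ with $g=1$, so that $F_1(x,\theta)\ll\min(1,1/(H\|\theta\|))$ for $x\asymp X_1$.

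\subsection{Sampling}
\begin{lemma}\label{lem:sample}
Let $\cR$ be a block of primes of size $R$, where $u^{0.9}\le\log R\le u^{0.995}$, with parts $\cR_i$. Let $|\phi|\le1$. Let $c(x)$ and $\alpha(x)$ be any functions, with $c$ bounded by $1$ and supported on $x\asymp X_1$. Then
$$\Big|\int c(x)F_{T_\cR\phi}(x,\alpha(x))\frac{dx}x\Big|^2\ll\E_i\int\sup_\Gamma\big|\E_{p\in\cR_i}c(z/p)F_1(z/p,\alpha(z/p)-p\Gamma)\big|\frac{dz}z+u^{-1/10}.$$
\end{lemma}

\begin{proof}
The integral on the left equals
$$\int\E_{m\in I(y)}\phi(m)\,\E_p\,c(py)e(\alpha(py)pm)\,\frac{dy}y.$$
Apply Cauchy--Schwarz in $(y,m)$ and expand the square. Pairs $p,q$ from the same part contribute $O(1/u)$. For the others, substitute $z=pqy$ and $n=pqm$. This bounds the left side of the lemma by a constant times $1/u+\E_i\int\E_{q\notin\cR_i}V_q(\Psi_i)\,dz/z$, where
$$\Psi_i(n):=\E_{p\in\cR_i}p\one_{p\mid n}\,c(z/p)e(\alpha(z/p)n/p),\qquad V_q(\Psi):=\sup_\Gamma|\E_{n\in I(z)}q\one_{q\mid n}\Psi(n)e(\Gamma n)|.$$
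The supremum in the lemma is $\sup_\Gamma|\E_n\Psi_i(n)e(-\Gamma n)|$. We compare the two, using independence of residues.

We have $|\Psi_i|\le\omega_i/\fm(\cR_i)$, where $\omega_i(n)$ counts prime factors in $\cR_i$, and $u^{-3}\ll\fm(\cR_i)\le1/u$. Let $\Phi:=\Psi_i\one_{\omega_i\le1}$, so that $\Phi\ll u^3$. Replacing $\Psi_i$ by $\Phi$ changes either quantity by $O(1/u)$ on average over $z$.

The window contains $\asymp H$ multiples of $q$, and no two of them share a prime of $\cR_i$. So $\E_nq\one_{q\mid n}\omega_i(n)/\fm(\cR_i)$ has bounded second moment. We may therefore replace $V_q$ by $V_q':=\min(V_q,u^{1/10})$ at a cost $O(u^{-1/10})$. Both estimates are uniform in $c$ and $\alpha$.

Fix the residues modulo the primes of $\cR_i$. Up to a negligible error, the function $j\mapsto\Phi(n_0+j)$ is one of $H^{O(|\cR_i|)}$ possibilities: for each $p$ we need one amplitude and one frequency, to within $H^{-2}$. For each possibility, the $V'_q$ with $q\notin\cR_i$ are independent. By Hoeffding's inequality, their average exceeds its expectation by $u^{-1/10}$ with probability at most $\exp(-|\cR|u^{-1/2})$. This survives a union bound, since $|\cR_i|\log H\ll|\cR|u^{-1}\log u$.

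Finally, Lemma~\ref{lem:line} bounds the expectation by $\sup_\Gamma|\E_n\Phi(n)e(\Gamma n)|+O(u^3H^{-c})$. The error is acceptable as $C_0$ is large.
\end{proof}

\subsection{Two applications of sampling}
\begin{proof}[Proof of Proposition~\ref{prop:bil}]
Put $\delta:=u^{-c_0}$ and $F:=F_{\lambda w}$. We show that $\cB(\lambda w)\ge\delta^{O(1)}$ with an absolute exponent, which suffices.

Let $\alpha(x)$ maximise $|F(x,\alpha)|$ for $x\in[X_1,2X_1]$. Let $c(x)$ be the conjugate phase of $F(x,\alpha(x))$ where this has modulus at least $\delta/2$, and $0$ elsewhere. Then $\int cF\,dx/x\gg\delta$. Apply \eqref{eq:ram} with $a=0.95$, and then Lemma~\ref{lem:sample}. We find a part $\cP$ of a block with the following property. For $z\asymp X_1P$ in a set of logarithmic measure $\delta^{O(1)}$, there is $\Gamma$ such that a proportion $\delta^{O(1)}$ of $p\in\cP$ satisfy
$$c(z/p)\ne0,\qquad\|\alpha(z/p)-p\Gamma\|\le\delta^{-O(1)}/H.$$
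By pigeonholing we can adjust $\Gamma$ so that the error is at most $\delta^2/H$. This defines a function $\beta'(z)$ with
$$\int_{z\asymp X_1P}\E_{p\in\cP}|F(z/p,p\beta'(z))|^2\,\frac{dz}z\ge\delta^{O(1)}.$$

For each $p\in\cP$, now take $\alpha(x):=p\beta'(px)$ and $c(x):=\frac12\overline{F(x,\alpha(x))}$, with $c(x)=0$ if $px$ is outside the range of integration. Apply \eqref{eq:ram} with $a=0.98$ and Lemma~\ref{lem:sample}, and average over $p$. We find a part $\cQ$ of a block such that the following holds for $z\asymp Z$ in a set of logarithmic measure $\delta^{O(1)}$. With $\beta'_q:=\beta'(z/q)$, there are $\beta_p$ and $|a_p|,|b_q|\le1$ such that
\begin{equation}\label{eq:pre}
\big|\E_{p,q}\,a_pb_q\,\overline{F(z/pq,\,p\beta'_q)}\,F_1(z/pq,\,p\beta'_q-q\beta_p)\big|\ge\delta^{C_2}.
\end{equation}
Here $C_2$ is an absolute constant.

Fix such a $z$. Take $\theta_p,\theta'_q$ from Lemma~\ref{lem:twosided}, applied with $\epsilon=H^{-1/2}$ and with $u^{-20}$ in place of $\delta$. Its exceptional pairs form a proportion $O(u^{-14})$ of $\cP\times\cQ$. Put $C_3:=C_2+1$, and partition $\R/\Z$ into arcs of length $\asymp\delta^{C_3}/(HPQ)$. Call two arcs \emph{close} if they are within $\delta^{-C_3}/(HPQ)$ of each other. By the decay of $F_1$, restricting \eqref{eq:pre} to the pairs with $\theta_p$ and $\theta'_q$ in close arcs costs $O(\delta^{C_3})$.

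Consider two close arcs with centres $\Gamma_1,\Gamma_2$, and choose real representatives in a common short interval. For $\theta_p$ in the first and $\theta'_q$ in the second,
\begin{align*}
F(z/pq,\,pq\theta'_q)&=e(z(\theta'_q-\Gamma_2))\,F(z/pq,\,pq\Gamma_2)+O(\delta^{C_3}),\\
F_1(z/pq,\,pq(\theta'_q-\theta_p))&=e(z(\theta'_q-\theta_p))\int_0^1e((\Gamma_2-\Gamma_1)zt/Y)\,dt+O(\delta^{C_3}).
\end{align*}
The errors total $O(\delta^{C_3})$, and the phases can be absorbed into $a_p$ and $b_q$.

Let $\mathfrak b$ be the supremum in the definition of $\cB$ at $z$. Let $\mu_1,\mu_2$ be the weights of the primes belonging to the two arcs. Their main term is at most $\min(\mathfrak b,2\mu_1\mu_2)\ll\sqrt{\mathfrak b\mu_1\mu_2}$. Each arc is close to $O(\delta^{-2C_3})$ others, so Cauchy--Schwarz gives $\delta^{C_2}\ll\delta^{-2C_3}\sqrt{\mathfrak b}$. Integrating over $z$ completes the proof.
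\end{proof}

\part{Intervals of polylogarithmic length}

\section{Global structure of the frequencies}

Fix $0<\eps_0<1/10$ and $B\ge1$. Let $P_0=L^C$, with $C$ large in terms of these. Let $D$ be an integer with $P_0/2\le D\le X^{1/C}$, and let $\cD$ be the set of integers in $(D,2D]$ with no prime factor up to $P_0$. Any $m\le X^{O(1)}$ shares a factor with only $O(DL/P_0)$ elements of $\cD$. Let $N\le X^2$ and $X^{1/3}\le Y\le X^{1.1}$, and suppose that $H_0:=N/Y\ge D^{10}$.

Let $V$ be a finite set of \emph{vertices} $v$, each with a position $x_v\asymp N$ and a frequency $\alpha_v\in[0,1]$. Assume that at most $K:=L^B$ vertices have $\log x_v$ in any interval of length $1/Y$. An \emph{edge} is a tuple $(v,v',r,s)$, with coprime \emph{labels} $r,s\in\cD$, such that for some integer $\mu$
$$|\log(rx_v/sx_{v'})|\le2/Y,\qquad|s\alpha_v-r\alpha_{v'}-\mu|\le4D/H_0.$$
The integer $\mu$ is unique. Reversing an edge gives the edge $(v',v,s,r)$.

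\begin{theorem}[Global structure theorem]\label{thm:label}
There are rationals $b_v$ with $\den(b_v)\le X^{\eps_0}$ and $|b_v|\le X^3$ such that $sb_v-rb_{v'}=\mu$ for all but $O(YD^2L^{-B})$ edges.
\end{theorem}

\subsection{Walks}
Put $\delta:=L^{-2B}$. Repeatedly deleting vertices with fewer than $\delta D^2$ outgoing edges loses $O(YD^2L^{-B})$ edges. We may assume that at least $\delta YD^2$ edges remain. Consider the stationary simple random walk on the remaining graph. It is reversible, and a given walk of length $n$ has probability at most $Y^{-1}(\delta D^2)^{-n}$.

We only use lengths with $D^n\le X^{17}$. An event is \emph{likely} if it fails with probability $O(L^{-3B})$. We write $a\lessapprox b$ if $a\le D^{\gamma n}b$, where $\gamma$ can be made arbitrarily small by increasing $C$. Thus $(nK/\delta)^{O(n)}\lessapprox1$. Also, if $m$ is a product of at most $n$ labels, the divisor function satisfies $\tau_{n+1}(m)\le(n+1)^{\log m/\log P_0}\lessapprox1$.

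Consider a walk $\gamma$ with edges $(v_{i-1},v_i,r_i,s_i)$, $1\le i\le n$. Put
$$d_i:=s_1\cdots s_ir_{i+1}\cdots r_n,\qquad R:=d_0,\qquad S:=d_n.$$
Then $d_ix_{v_i}=Rx_{v_0}(1+O(n/Y))$, so $d_i\asymp R$. The \emph{start} of $\gamma$ is $(v_0;r_1,\dots,r_n)$, and its \emph{end} is the start of the reversed walk $\overline\gamma$. There are $\lessapprox1$ walks with a given start and end. A \emph{solution} along $\gamma$ is a sequence $(b_i)$ with $s_ib_{i-1}-r_ib_i=\mu_i$ for all $i$.

Call $\gamma$ \emph{proper} if its $2n$ labels are pairwise coprime. This is likely, since each step fails with probability $O(KL/(\delta P_0))$. By the Chinese remainder theorem, a proper walk has an integer solution $(m_i)$, unique up to adding an integer multiple of $(d_i)$. Since $s_id_{i-1}=r_id_i$, summing the edge relations gives
\begin{equation}\label{eq:top}
\frac{\alpha_{v_i}-m_i}{d_i}=\frac{\alpha_{v_0}-m_0}R+O\Big(\frac n{H_0R}\Big).
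\end{equation}
This common value is the top element of Walsh's pyramid. Put $\kappa(\gamma):=m_0/R\in\mathbb Q/\Z$, so that $\kappa(\overline\gamma)=m_n/S$.

Let $\eps:=\eps_0/1000$. Given a function $\Xi$ from starts to $\mathbb Q/\Z$, call a walk of length $n$ \emph{good} if it is proper and $\den(\kappa(\gamma)-\Xi(\text{start of }\gamma))\le D^{\eps n}$. Call it \emph{regular} if all its subwalks, in both directions, are good.

\begin{lemma}\label{lem:regular}
There is a choice of $\Xi$ for which a walk of any given length is likely to be regular.
\end{lemma}

\begin{proof}
We define $\Xi$ by induction on the length $n$, with $\Xi=0$ for $n=0$. Call a proper walk of length $n$ \emph{admissible} if its shorter subwalks are good in both directions. It suffices to ensure that a walk of length $n$ is admissible but not good with probability at most $D^{-\eps n/3}$. The lemma then follows by considering a shortest subwalk that is not good.

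Deleting the last edge of $\gamma$ replaces $\kappa(\gamma)$ by $r_n\kappa(\gamma)$. So two admissible walks with the same start satisfy
\begin{equation}\label{eq:weak}
\den(\kappa(\gamma)-\kappa(\gamma'))\le2D^{1+2\eps n}.
\end{equation}
Call them \emph{discordant} if this denominator exceeds $D^{\eps n}$.

Suppose that admissible walks $\gamma_{ij}$, with $i,j\in\{1,2\}$, join two starts, with products $R_i$, to two ends, with products $S_j$. Consider
$$\sum_{i,j}(-1)^{i+j}\big(\kappa(\gamma_{ij})-\kappa(\overline{\gamma_{ij}})\big).$$
By \eqref{eq:top} this is $O(n/(H_0D^n))$ modulo $1$, because the frequencies cancel. By \eqref{eq:weak}, applied at both starts and both ends, its denominator is at most $16D^{4+8\eps n}$. Hence it is zero. So the denominator of $\kappa(\gamma_{11})-\kappa(\gamma_{12})$ divides both $R_1$ and $R_2S_1S_2$. As the walks are proper, it divides $\gcd(R_1,R_2)$.

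It follows that if two starts each send a discordant pair to the same two ends, then $\gcd(R_1,R_2)>D^{\eps n}$. Given $R_1$, at most $\tau_{n+1}(R_1)(2D)^nD^{-\eps n}$ tuples of labels have this property. The labels and an end determine a start in $\lessapprox1$ ways. There are $\lessapprox YD^{2n}$ pairs of ends with compatible positions. So there are $\lessapprox YD^{3n-\eps n}$ discordant pairs in all.

At each start, let $\Xi$ be the value of $\kappa$ on an admissible walk that is discordant with as few others as possible. The square of that number is at most the number of ordered discordant pairs at this start. There are $\lessapprox YD^n$ starts. By Cauchy--Schwarz, $\lessapprox YD^{2n-\eps n/2}$ admissible walks are not good, which gives the required probability.
\end{proof}

\subsection{Extraction of rational solutions}
\begin{proof}[Proof of Theorem~\ref{thm:label}]
Call a solution \emph{small} if $\den(b_i)\le X^{\eps_0}$ and $|b_i|\le X^3$ for all $i$. Let $\ell$ be minimal with $D^\ell\ge X^8$. We claim that a walk of length $n\in\{2\ell,2\ell+1\}$ is likely to have a small solution.

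Let $j$ be minimal with $D^j\ge YX^\eps$. Write $R=R't$, where $t:=r_{n-j+1}\cdots r_n\le YX^{2\eps}$. Group the regular walks by their end and by $(v_0;r_1,\dots,r_{n-j})$. There are $\lessapprox Y^2D^{2n-j}$ groups, and each contains $\lessapprox1$ walks with a given value of $t$. So the groups in which $t$ is constant have total probability at most $X^{-\eps/2}$.

Take $\gamma$ in any other group, and $\widetilde\gamma$ in the same group with $\widetilde t\ne t$. Comparing positions gives $|\widetilde t-t|\le X^{3\eps}$. Put $\theta:=(\alpha_{v_0}-m_0)/R$, and define $\widetilde\theta$ likewise. The common initial labels show that $\widetilde t\widetilde\theta-t\theta$ is a rational with denominator at most $D^{2\eps n}$. The common end and \eqref{eq:top} show that $\widetilde\theta-\theta$ is within $O(1/R)$ of such a rational. Eliminating $\widetilde\theta$, we get
$$\theta=\rho+O(1/R'),\qquad\den(\rho)\le|\widetilde t-t|\,D^{4\eps n}\le X^{\eps_0}.$$
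Then $b_i:=m_i+d_i\rho$ is a solution, and $\alpha_{v_i}-b_i\ll t$ by \eqref{eq:top}. This proves the claim.

A proper walk of length $\ell$ has at most one small solution. Indeed, the difference $(e_i)$ of two satisfies $Se_0=Re_\ell$. After clearing denominators, $e_0$ becomes a multiple of $R$ of modulus less than $R$, so $e_0=0$. Write $b(\gamma)$ for the initial value of this solution, when it exists.

By reversibility and the claim for $n=2\ell$, two independent walks of length $\ell$ from a stationary vertex $v$ are likely to have the same value $b(\gamma)$. Let $b_v$ be the most probable value, or $0$ if there is none. Then $b(\gamma)=b_v$ is likely. The claim for $n=2\ell+1$ now shows that the middle edge is likely to satisfy $sb_v-rb_{v'}=\mu$. That edge is uniformly distributed among $O(K^2YD^2)$ edges, and the theorem follows.
\end{proof}

\section{Proof of the polylogarithmic estimate}

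We now prove Theorem~\ref{thm:poly}. After a dyadic decomposition in $d$, it suffices to show that $\cU(a*h;X_1,H)\ll L^{-4}$. Here $|a_d|\le1$ is supported on $\cD$, and $h$ is $\lambda w$ restricted to $(N/4,4N]$, where $N=X_1/D$. We take $\tau:=L^{-100}$ and $B:=1000$, and let $\eps_0$ be a small absolute constant.

\subsection{The space of lifts}
Give $\mathcal Z:=\R_{>0}\times\R/\Z$ the measure $dx\,d\alpha/Y$. For $z=(x,\alpha)$, write $z_d:=(x/d,d\alpha)$. With $\phi:=F_h$, we have
$$F_{a*h}(z)=\sum_d\frac{a_d}d\phi(z_d),\qquad|\phi|\le2,\qquad\|\phi\|_2\ll1,$$
the last by Parseval's identity.

Divide $\mathcal Z$ into cells of width $1/Y$ in $\log x$ and $1/\lceil H_0\rceil$ in $\alpha$. Let $\mathcal C$ be the union of the cells on which $|\phi|$ reaches $\tau$. Moving a point by a small constant times $\tau$ of a cell's dimensions changes $|\phi|$ by at most $\tau/2$. So Parseval's identity shows that each column contains $O(\tau^{-4})$ of these cells. Their lower left corners $(x_v,\alpha_v)$ form a vertex set $V$. Take $b_v$ from Theorem~\ref{thm:label}.

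Let $\Omega$ be the set of triples $\omega=(x,b,\Theta)$ with $x>0$, $b\in\mathbb Q/\Z$, $\den(b)\le X^{\eps_0}$ and $|\Theta|\le X^6$. Give it the measure $dx\,d\Theta/(xY)$, with counting measure in $b$. The projection $\omega\mapsto(x,b+\Theta/x)\in\mathcal Z$ preserves measure locally, and we pull $\phi$ back along it. Lift a point $(x,\alpha)$ of the cell $v$, with $\alpha\in[0,1)$, to $(x,b_v,x(\alpha-b_v))$. Let $\widetilde{\mathcal C}\subset\Omega$ be the set of these lifts.

For $d$ coprime to $\den(b)$, put $\omega_d:=(x/d,db,\Theta)$. This map preserves measure, and $\omega_d$ lies over $z_d$ if $\omega$ lies over $z$. Summing over such $d\in\cD$, define
$$G(\omega):=\sum_d\frac{a_d}d\phi(\omega_d),\qquad v_1(\omega):=\sum_d\frac{a_d}d(\phi\one_{\widetilde{\mathcal C}})(\omega_d),\qquad v_2(\omega):=\sum_d\frac1d(|\phi|^2\one_{\widetilde{\mathcal C}})(\omega_d).$$
These functions are bounded, and $\|v_1\|_2,\|v_2\|_2,\|v_2\|_1\ll1$. If $\omega$ lies over $z$, then $G(\omega)=F_{a*h}(z)+O(L/P_0)$.

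Let $\cD(z):=\{d\in\cD:z_d\in\mathcal C\}$, and let $\cD(\omega)$ be the set of $d$ as above with $\omega_d\in\widetilde{\mathcal C}$. As $\omega$ runs over the points above $z$, the sets $\cD(\omega)$ are disjoint subsets of $\cD(z)$. Let $E(z)$ be the sum of $1/(rs)$ over the coprime pairs $r,s\in\cD(z)$ that lie in no common $\cD(\omega)$. We claim that
\begin{equation}\label{eq:E}
\int_{\mathcal Z}E\ll\tau.
\end{equation}

Suppose that $z_r$ and $z_s$ lie in the cells $v$ and $v'$. Choose integers $m,m'$ such that $r\alpha+m$ and $s\alpha+m'$ lie in $[0,1)$. Then $(v,v',r,s)$ is an edge with $\mu=sm-rm'$. By \eqref{eq:coprime}, each edge arises from a set of $z$ of measure $O(1/Y)$. For all but $O(\tau YD^2)$ edges, $sb_v-rb_{v'}=\mu$ and $rs$ is coprime to $\den(b_v)\den(b_{v'})$. For these,
$$b:=(b_v-m)/r=(b_{v'}-m')/s$$
has the same denominator as $b_v$. So $r,s\in\cD(\omega)$ for $\omega=(x,b,x(\alpha-b))$. This proves \eqref{eq:E}.

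If $\omega$ lies over $z$, then $|G-v_1|(\omega)\ll\tau+\sum_{s\in\cD(z)\setminus\cD(\omega)}1/s$. Multiply by $v_2$ and integrate. Using \eqref{eq:E}, and noting that pairs that are not coprime contribute $O(L/P_0)$, we get
\begin{equation}\label{eq:Gv}
\int_\Omega|G-v_1|\,v_2\ll\tau.
\end{equation}

\subsection{Large values}
We use the Mellin transform $\widehat v(t):=\int v\,x^{it}\,dx/x$ on each line of fixed $(b,\Theta)$. On such a line, $\phi\one_{\widetilde{\mathcal C}}$ and $|\phi|^2\one_{\widetilde{\mathcal C}}$ have total variation $X^{O(1)}$. So, for an absolute constant $B_0$, the frequencies $|t|>X^{B_0}$ contribute $O(1/X)$ to the $L^2$ norms of $v_1$ and $v_2$.

On the lines with $\den(b)=q$, the sums over $d$ are diagonalised by $t$ and the characters $\chi$ modulo $q$. The multipliers are $\sum_da_d\chi(d)d^{-1+it}$ and $\sum_{d\in\cD}\chi(d)d^{-1+it}$.

Let $k$ be minimal with $D^k\ge X^{B_0}$, and apply the discrete mean value theorem~\cite[Theorem 9.4]{IK} to the $k$th power of a multiplier. The divisor bound of the previous section shows that the multiplier exceeds $\tau$ at no more than $\tau^{-2k}X^{O(1/C)}\le X^{\eps_0}$ well-spaced points $|t|\le X^{B_0}$. Hence there is a union $\cT_q$ of $O(X^{2\eps_0})$ unit intervals outside which all the multipliers are at most $\tau$ in this range.

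Let $v_i'$ be the part of $v_i$ with $t\in\cT_q$. Then $\|v_i-v_i'\|_2\ll\tau$, and therefore
$$\|v_1v_2-v_1'v_2'\|_1\ll\tau.$$
The transform of $v_1'v_2'$ is supported on $\cT:=\cT_q+\cT_q$, which has measure at most $X^{5\eps_0}$. Directly from the definition,
$$\widehat\phi(t)=Y\int_1^{1+1/Y}e(\Theta y)y^{-it}\,dy\ \sum_nh(n)e(bn)n^{-1+it}.$$
So by Lemma~\ref{lem:major}, the part of $G$ with $t\in\cT$ is $O(\tau)$ pointwise. This gives $\int G\,\overline{v_1'v_2'}\ll\tau$. With \eqref{eq:Gv}, we conclude that
$$\int_\Omega|G|^2v_2\ll\tau.$$

Put $\eta:=L^{-4}$, and suppose $|F_{a*h}(z)|\ge\eta$. Then $|G(\omega)|\gg\eta$ for all $\omega$ over $z$. Also
$$\sum_{s\in\cD(z)}\frac1s\gg\eta,\qquad\sum_{r\in\cD(z)}\frac{|\phi(z_r)|^2}r\gg\eta^2.$$
Multiplying these gives $\eta^3\ll E(z)+\sum_{\omega\text{ over }z}v_2(\omega)$. So these points $z$ have measure $O(\tau\eta^{-5})$. If $\sup_\alpha|F_{a*h}(x,\alpha)|\ge2\eta$, then $|F_{a*h}(x,\alpha)|\ge\eta$ on an interval of $\alpha$ of length $\gg\eta/H$. Therefore $\cU(a*h;X_1,H)\ll\eta+\tau\eta^{-6}\ll L^{-4}$, which proves Theorem~\ref{thm:poly}. \qed

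\part{Appendix}
\appendix

\section{Dirichlet polynomials on small sets}

\begin{lemma}\label{lem:major}
Fix $B_0\ge3$, and let $\eps_0$ be small in terms of $B_0$. Let $w$ be a weight with $|w|\le1$, and let $\den(b)\le X^{\eps_0}$. Let $J\subset[N,O(N)]$ be an interval, where $X^{0.9}\le N\le X^2$. Let $\cT$ have measure at most $X^{5\eps_0}$, with $t\ll X^{B_0}$ on $\cT$. Then, for every $A$,
$$\int_\cT\Big|\sum_{n\in J}\lambda(n)w(n)e(bn)n^{-1+it}\Big|\,dt\ll_AL^{-A}.$$
\end{lemma}

\begin{proof}
Let $q\le X^{\eps_0}$, let $\chi$ run over the characters modulo $q$, and let $t\ll X^{B_0}$. We use three standard estimates for intervals $J'\subset[M,O(M)]$ with $X^{1/1000}\le M\ll X^2$. Van der Corput's bounds, applied in each residue class, give
\begin{equation}\label{eq:vdc}
\sum_{n\in J'}\chi(n)n^{-1+it}=\one_{\chi=\chi_0}\frac{\varphi(q)}q\int_{J'}y^{-1+it}\,dy+O(X^{-c}),\qquad c=c(B_0)>0.
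\end{equation}
By duality, this implies the Hal\'asz--Montgomery inequality
\begin{equation}\label{eq:HM}
\sum_\chi\int_\cT\Big|\sum_{n\in J'}c_n\chi(n)n^{-1+it}\Big|^2dt\ll L\sum_{n\in J'}\frac{|c_n|^2}n.
\end{equation}
Finally, put $\mathcal M(\chi,t):=\sum_{n\in J'}\mu(n)\chi(n)n^{-1+it}$. If $q\le L^{A'}$ for a fixed $A'$, then $\mathcal M\ll L^{-A}$ for every $A$, by the Vinogradov--Korobov zero-free region and Siegel's theorem.

We claim that $\sum_\chi\int_\cT|\mathcal M|\,dt$ is $O(L^{O(1)})$ if $M\ge X^{1/100}$, and is $O(L^{-A})$ if $M\ge X^{1/2}$ and $q\le L^{A'}$. For $n>V:=M^{1/10}$, Vaughan's identity is
$$\mu=-\mu_{\le V}*\mu_{\le V}*1+\mu_{>V}*(\mu_{>V}*1).$$
By \eqref{eq:vdc}, the first term contributes $\ll L\,|\sum_{d\le V}\mu(d)\chi_0(d)/d|^2+X^{-c/2}$. This is acceptable in both cases.

In the second term, split the variables dyadically and separate them by Perron's formula. This costs $L^{O(1)}$ and translates $\cT$ by at most $X^3$. Cauchy--Schwarz and \eqref{eq:HM} then give the first claim. For the second claim, bound the mean square of the M\"obius factor by its supremum times its $L^1$ norm. The supremum is $O(L^{-A})$ for every $A$, and the $L^1$ norm is covered by the first claim.

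Now let $q=\den(b)$, and consider $\mu(n)e(bn)$. Write $n=dm$ with $d\mid q$ and $(m,q)=1$. By the bound for Gauss sums, $e(bdm)$ is a combination of characters modulo $q$ with coefficients $O((q/d)^{-1/3})$. The first claim bounds the integral by $q^{-1/4}L^{O(1)}$, which suffices if $q>L^{A'}$ with $A'$ large. The second claim handles smaller $q$. This proves the lemma with $\mu$ in place of $\lambda w$, for all $N\ge X^{0.6}$.

Lastly, $\lambda$ is the convolution of $\mu$ with the indicator function of the squares, and squares above $X^{1/10}$ contribute negligibly. Also $w=1*k$, with $k$ supported on the divisors of $W$ and $|k(d)|\le2^{\omega(d)}$, where $\omega(d)$ is the number of distinct primes dividing $d$. So $\lambda w=(\lambda k)*\lambda$ and $\sum|k(d)|/d\ll L$. The lemma follows from the triangle inequality.
\end{proof}

\end{document}
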